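\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{question}[equation]{Open Question}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\title{The Subgroup Growth Gap for Finitely Presented Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $\gamma<1/3$, a finitely presented group with subgroup growth at most $n^{(\log\log n)^\gamma}$ has polynomial subgroup growth. No such gap exists for finitely generated groups. Using products of Schur covers of alternating groups, we construct a finitely presented group of growth type $n^{\log n/(\log\log n)^2}$, so the gap is strictly narrower than the one for linear groups. Finally, we show that raising the exponent $\gamma$ above $5$ would prove that infinitely many Fermat numbers are composite.
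\end{abstract}

\maketitle

\section*{Introduction}
\subsection*{Motivation}

Let $s_n(\Gamma)$ be the number of subgroups of index at most $n$ in a finitely generated group $\Gamma$. The groups of \emph{polynomial subgroup growth} (PSG) were determined by Lubotzky, Mann and Segal \cite{LMS}. The \emph{gap problem} asks how slowly $s_n(\Gamma)$ can grow when it is not polynomially bounded.

For linear groups the answer is $n^{\log n/\log\log n}$, the growth type of $\SL_3(\Z)$; see \cite{Lubotzky} and \cite[Chapter 8]{LS}. For finitely generated groups there is no gap. Lubotzky, Pyber and Shalev \cite{LPS} realised the type $n^{\log n/(\log\log n)^2}$, Segal \cite{Segal} found groups of arbitrarily slow superpolynomial growth, and Pyber \cite{Pyber04} filled in the rest of the spectrum.

These constructions do not supply finite presentations, and the growth types of finitely presented groups are left as an open problem in \cite{LS}. In this paper we study the gap problem for this class. There are only countably many finitely presented groups, so a diagonal argument shows that some gap exists, but it gives no bound. As far as we know, both extremes have remained possible: the linear gap might hold for all finitely presented groups, or there might be non-PSG examples below $n^{g(n)}$ for every computable function $g$ tending to infinity. We show that neither is the case.

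Our starting point is an idea of Corob Cook and Vannacci \cite[Section 2]{CV}. An infinite product of alternating groups is not finitely presented as a profinite group, because its Schur multiplier is too large. They show, for the product they consider, that this is the only obstruction: the product of the \emph{Schur covers} is finitely presented. This suggests looking for slow growth in products of Schur covers. Profinite relations are only limits of words, however, so the relations of an abstract group have to be found by other means.

\subsection*{Main results}

In Section \ref{sec:gap} we establish the gap.

\begin{introthm}\label{thm:gap}
Let $\Gamma$ be a finitely presented group and let $\gamma<1/3$. If
$$s_n(\Gamma)\le n^{(\log\log n)^\gamma}$$
for all large $n$, then $\Gamma$ has polynomial subgroup growth.
\end{introthm}

In particular, the slowest groups of \cite{Segal} do not even share their profinite completions with finitely presented groups. The proof, which uses the classification of finite simple groups, runs as follows. Slow growth forces non-Frattini chief factors of large rank to have enormous characteristic. A finite presentation describes such a factor by a system of polynomial equations of controlled size, and the arithmetic Nullstellensatz then lets us change the characteristic. This way of moving solutions between fields is familiar from Koiran \cite{Koiran}, and was applied to group representations by Kuperberg \cite{Kuperberg}.

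In Section \ref{sec:covers} we show that the linear gap fails.

\begin{introthm}\label{thm:slow}
There are a finitely presented group $\Gamma$ and constants $c,C>0$ such that, for all large $n$,
$$n^{c\log n/(\log\log n)^2}\le s_n(\Gamma)\le n^{C\log n/(\log\log n)^2}.$$
\end{introthm}

Up to a cyclic factor on top, the finite quotients of this group are images of products of Schur covers of distinct alternating groups (Proposition \ref{prop:quotients}). As in \cite{CV}, we control all the factors at once by working with the covers, whose multipliers vanish. Finitely generated groups with similar finite quotients appear in \cite{LPS}, \cite{Pyber04} and \cite{KN}.

These two theorems do not locate the exact threshold. In Section \ref{sec:fermat} we use another product of Schur covers to show that there is an arithmetic obstacle to any substantial improvement of Theorem \ref{thm:gap}.

\begin{introthm}\label{thm:fermat}
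If the statement of Theorem \ref{thm:gap} holds for some $\gamma>5$, then infinitely many Fermat numbers $2^{2^j}+1$ are composite.
\end{introthm}

This conclusion is expected to be true, but to our knowledge it has not been proved.

\section{Preliminaries and notation}

The letters $c,C$ denote positive constants, which may change from line to line. The \emph{rank} of a group is the least $r$ such that all its finitely generated subgroups are $r$-generated. An elementary abelian group of order $p^b$ has at least $p^{\lfloor b^2/4\rfloor}$ subgroups. For standard facts on soluble minimax groups we refer to \cite{LR}.

\subsection{Subgroup growth}

We will use the following known results.

\begin{thm}\label{thm:known}
Let $\Gamma$ be a finitely generated group.
\begin{enumerate}[(i)]
\item $\Gamma$ has PSG if and only if its finite quotients have bounded rank \cite{MS,LMS}.
\item Suppose that $\log s_n(\Gamma)=o((\log n)^2/\log\log n)$. If $\Gamma$ is linear over $\C$ or virtually residually nilpotent, then it is virtually soluble of finite rank \cite[Chapter 8]{LS}. If $\Gamma$ is metabelian, then it has finite rank \cite{SS}, and hence is minimax.
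\end{enumerate}
\end{thm}

\subsection{Linear groups}

For $d\ge71$, a finite subgroup of $\GL_d(\C)$ has an abelian subgroup of index at most $(d+1)!$ by \cite{Collins}. We need two standard consequences of this form of Jordan's theorem.

\begin{lem}\label{lem:jordan}
There is a function $J(d)\le (d+1)^{Cd}$ such that:
\begin{enumerate}[(i)]
\item every virtually soluble subgroup of $\GL_d(\C)$ has a triangularisable subgroup of index at most $J(d)$;
\item every soluble irreducible subgroup of $\GL_d(\F_p)$ has an abelian subgroup of index at most $J(d)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $G$ be the Zariski closure of the group induced on the sum of the composition factors. Then $G^0$ is a torus. The subgroup preserving each weight space has index at most $d!$ and centralises $G^0$. It equals $G^0F$ for some finite group $F$ by \cite[Lemma 10.10]{Wehrfritz}. Applying Jordan's theorem to $F$ gives an abelian subgroup of $G$ of the required index, and its preimage is triangularisable.

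(ii) By the Fong--Swan theorem the Brauer character lifts to a complex character of degree $d$, which is faithful. Jordan's theorem now applies.
\end{proof}

\subsection{Changing the characteristic}

Consider $s$ polynomials in $\Z[X_1,\ldots,X_m]$ of degree at most $\delta$, where $\delta\ge2$, with coefficients of absolute value at most $e^h$. Suppose they have exactly $T<\infty$ common complex zeros. Then there is a positive integer $\mathfrak a$ with
\begin{equation}\label{eq:nullstellensatz}
\log\mathfrak a\le(1+h+\log s)\,\delta^{Cm}
\end{equation}
such that they have exactly $T$ common zeros over $\overline{\F}_p$ for every prime $p\nmid\mathfrak a$. Here $C$ is absolute. This is \cite[Theorem 1]{KPS} for $T=0$ and \cite[Theorem 2.1]{DOSS} in general.

\begin{lem}\label{lem:transfer}
Consider a system of at most $\delta$ equations over $\Z$ in $m$ variables, with degrees at most $\delta$ and coefficients of absolute value at most $\exp(\delta^2)$, where $\delta\ge2$. For a suitable absolute constant $C$:
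\begin{enumerate}[(i)]
\item if it has a solution over $\overline{\F}_p$ with $\log p>\delta^{Cm}$, then it has one over $\C$;
\item if it has a solution over $\C$, then it has one over a finite field $\F_q$ with $\log q\le\delta^{Cm}$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) is the case $T=0$ above.

For (ii), suppose first that the solution set is infinite. Then it contains an irreducible curve of degree at most $\delta^m$, on which some coordinate $X_i$ is non-constant. The smooth completion of the curve has at most $\delta^m$ points at infinity, so $X_i$ omits at most $\delta^m$ values. We may therefore add an equation $X_i=j$, with $j$ an integer between $0$ and $\delta^m$, without losing all solutions. After at most $m$ such steps the number $T$ of solutions satisfies $1\le T\le\delta^m$.

Take $\mathfrak a$ as in \eqref{eq:nullstellensatz} and a prime $\ell$ dividing $\mathfrak a+1$. The Frobenius map permutes the $T$ solutions over $\overline{\F}_\ell$, so each of them is defined over a field of order at most $(\mathfrak a+1)^T$.
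\end{proof}

\subsection{Schur covers}\label{sec:schur}

For $m\ge8$, the Schur cover $A_m^*$ of the alternating group $A_m$ is a double cover. It is perfect and has trivial multiplier. Hence, if $Z$ is central in a group $G$, every homomorphism $A_m^*\to G/Z$ lifts uniquely to $G$. Proper subgroups of $A_m^*$ have index at least $m$. We also recall that two perfect subgroups which commute modulo the centre must commute, by the three subgroups lemma.

Write $A=A_{10}$ and $A^*=A_{10}^*$. For $I\subseteq[10]=\{1,\ldots,10\}$, let $A^*(I)$ be the preimage of $\Alt(I)$ in $A^*$. It is perfect if $|I|\ge5$, and it commutes with $A^*(I')$ if $I\cap I'=\emptyset$.

\section{A gap for finitely presented groups}\label{sec:gap}

Call a finitely generated group \emph{slow} if it satisfies the inequality of Theorem \ref{thm:gap} for some $\gamma<1/3$ and all large $n$. Quotients and finite index subgroups of slow groups are slow. In this section constants may depend on the group and on its presentation.

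\begin{lem}\label{lem:test}
Let $\Gamma$ be slow, and fix $c,C>0$. There are only finitely many integers $r\ge2$ for which $\Gamma$ has a non-trivial finite quotient $P$ with at least $|P|^{cr/\log^2r}$ subgroups and with $\log\log|P|\le Cr^3\log^2r$.
\end{lem}
\begin{proof}
The first condition forces $|P|\to\infty$ as $r\to\infty$. Taking $n=|P|$ then gives $cr/\log^2r\le(Cr^3\log^2r)^\gamma$, which bounds $r$.
\end{proof}

We present each finitely presented group on a finite symmetric generating set, and include the relations $xx^{-1}=1$. Its representations of degree $d$, over any field, are then the solutions of $O(d^2)$ integer equations of bounded degree in $O(d^2)$ variables. A matrix entry of a word of length $L$ is a polynomial of degree at most $L$, whose coefficients are non-negative and sum to at most $d^L$. A subgroup of index at most $J$ has Schreier generators of length at most $2J$.

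\subsection{Non-abelian chief factors}

\begin{lem}\label{lem:char}
Let $\Gamma$ be finitely presented and slow. Suppose that the image of $\rho:\Gamma\to\GL_d(\overline{\F}_p)$ contains a non-abelian simple group $S$ of order divisible by $p$. Then $\log\log p\le Cd^3\log^2d$.
\end{lem}
\begin{proof}
Put $J=J(d)$. We may assume that $p>\max(J,d)$. Let $K\le\Gamma$ have index at most $J$. Elements of order $p$ act trivially on the cosets of $\rho(K)$ in $\rho(\Gamma)$, so $\rho(K)$ contains $S$. Hence the algebra spanned by $\rho(K)$ is not commutative modulo its radical.

The ideal generated by the additive commutators of the Schreier generators is therefore not nilpotent, and so contains a non-zero idempotent. The trace of this idempotent is non-zero because $p>d$. The algebra is spanned by products of at most $d^2$ generators. So there are Schreier generators $k_1,k_2$ and such a product $w$ for which the polynomial
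$$f_K=\operatorname{tr}\big((k_1k_2-k_2k_1)w\big)$$
does not vanish at $\rho$. It has degree at most $2J(d^2+2)$, and it vanishes at every representation in which $K$ is triangularisable.

To the equations for a representation of degree $d$, add a variable $X_0$ and the equation $X_0\prod_Kf_K=1$, where $K$ runs over all subgroups of index at most $J$. Since $\Gamma$ is slow, $\log s_J(\Gamma)=O(d\log^2d)$. Thus Lemma \ref{lem:transfer} applies with $m=O(d^2)$ and $\log\delta=O(d\log^2d)$.

This system has a solution over $\overline{\F}_p$. By Lemma \ref{lem:jordan}(i), a complex solution would give a linear quotient of $\Gamma$ which is not virtually soluble, contrary to Theorem \ref{thm:known}(ii). Lemma \ref{lem:transfer}(i) now gives the bound.
\end{proof}

\begin{prop}\label{prop:soluble}
A slow finitely presented group $\Gamma$ has a finite index subgroup all of whose finite quotients are soluble.
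\end{prop}
\begin{proof}
Let $M\cong S^t$ be a non-abelian chief factor of a finite quotient of $\Gamma$, and put $P=\Gamma/C_\Gamma(M)$. Then $S^t\le P\le\Aut(S)\wr\Sym(t)$. We claim that $|P|$ is bounded.

Suppose that $S$ has Lie type in characteristic $p$, with Sylow $p$-subgroups of order $p^a$. We use three standard facts, in which the constants are absolute (see \cite[Chapters 2 and 3]{GLS}):
\begin{enumerate}[(a)]
\item $|\Aut(S)|\le p^{Ca}$;
\item $S$ contains an elementary abelian $p$-group of rank at least $ca$;
\item $\Aut(S)$ has a faithful representation over $\overline{\F}_p$ of degree at most $Ca$.
\end{enumerate}
For (c), induce the adjoint representation of the group of inner-diagonal automorphisms.

Put $r=at+1$. By (c), $P$ has a faithful representation of degree $O(r)$, so $\log\log p\le Cr^3\log^2r$ by Lemma \ref{lem:char}. By (a), $|P|\le p^{Cr\log r}$. By (b), $P$ has at least $p^{cr^2}$ subgroups when $r$ is large. Lemma \ref{lem:test} bounds $r$, and therefore also $p$ and $|P|$.

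If $S=A_k$, put $r=kt$. For the finitely many remaining groups $S$, put $r=2t$. In both cases $\log|P|=O(r\log r)$ and $P$ has at least $2^{cr^2}$ subgroups, so Lemma \ref{lem:test} applies again. The claim follows.

Consequently, some finite index normal subgroup of $\Gamma$ centralises all these chief factors. Its image in each finite quotient of $\Gamma$ is soluble, and each of its own finite quotients is a quotient of such an image.
\end{proof}

\subsection{Abelian chief factors}

A finite soluble primitive group has the form $\F_p^d\rtimes H$, with $H\le\GL_d(\F_p)$ irreducible. We call $d$ its \emph{dimension}.

\begin{prop}\label{prop:affine}
Let $\Gamma$ be a slow finitely presented group whose finite quotients are soluble. Then its finite primitive quotients have bounded dimension.
\end{prop}
\begin{proof}
Let $V\rtimes H$ be such a quotient, with $V=\F_p^d$ and $d$ large. By Lemma \ref{lem:jordan}(ii), some subgroup $K$ of index at most $J(d)$ in $\Gamma$ has image $V\rtimes H_0$ with $H_0$ abelian. If $H_0=1$, some Schreier generator of $K$ maps to a non-zero translation. Otherwise the image is non-abelian, and the commutator of some two Schreier generators does. By irreducibility, the conjugates of this translation by words of length at most $d$ span $V$. We obtain words $w_1,\ldots,w_d$, of length at most $8J(d)+2d$, which map to a basis of $V$.

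Consider the equations for an affine action of $\Gamma$ on $d$-space in which $w_i$ is the translation by the $i$th standard basis vector. They have a solution over $\F_p$. Lemma \ref{lem:transfer} applies with $m=O(d^2)$ and $\log\delta=O(d\log d)$. So there is a solution over a field $\F_q$ with
$$\log\log q\le Cd^3\log d.$$
Indeed, either $q=p$ will do, or we can use the two parts of that lemma in turn. Let $P$ be the image of $\Gamma$ in the affine group of $\F_q^d$. Then $\log\log|P|\le Cd^3\log d$.

Let $\ell$ be the characteristic of $\F_q$, and let $T$ be the group of translations in $P$. Since $T$ spans $\F_q^d$, we have $|T|\ge\ell^d$ and $C_P(T)=T$. Write $U=O_\ell(P)\ge T$ and $|U|=\ell^a$. The soluble group $P/U$ acts faithfully and completely reducibly on the sum of the composition factors of $T$. The P\'alfy--Wolf theorem \cite[Theorem 3.5]{MW} gives $|P/U|\le|T|^{9/4}$, so $|P|\le\ell^{4a}$.

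The group $U$ is unitriangularisable of degree $d+1$, so it has a series of length $\lambda=\lceil\log_2(d+1)\rceil$ with elementary abelian factors. One of them has rank at least $a/\lambda$. As $a\ge d$, the number of subgroups of $P$ is at least
$$\ell^{ca^2/\lambda^2}\ge|P|^{c'd/\log^2d}$$
for a constant $c'>0$. Lemma \ref{lem:test} now bounds $d$.
\end{proof}

\subsection{Frattini factors}

The remaining step does not need a finite presentation.

\begin{lem}\label{lem:nilpotent}
Let $\Gamma$ be a slow group such that every finite quotient of $\Gamma$ has nilpotent derived subgroup. Then $\Gamma$ has PSG.
\end{lem}
\begin{proof}
Let $N=[\Gamma,\Gamma]$, with lower central series $(N_j)$. By Theorem \ref{thm:known}(i), it is enough to bound the ranks of the finite $p$-quotients of $N$ independently of $p$.

Theorem \ref{thm:known}(ii) shows that $\Gamma/N_2$ is minimax. Thus $N/N_2$ is $\pi$-minimax for some finite set of primes $\pi$. So is each $N_j/N_{j+1}$, being an image of a tensor power of $N/N_2$.

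Let $R_p$ be the intersection of the normal subgroups of $p$-power index in $N$. As $N/N_2N^p$ is finite, there are finitely many of each index. So $R_p$ is the intersection of those such subgroups $W$ which are normal in $\Gamma$. The finite index subgroup $K=C_\Gamma(N/N_2N^p)$ acts on each $N/W$ as a $p$-group, so $K/W$ is nilpotent. Hence $\Gamma/R_p$ is virtually residually nilpotent. By Theorem \ref{thm:known}(ii), it is virtually soluble of finite rank. This gives a bound for each individual prime $p$.

Fix $\ell\notin\pi$. Torsion-free nilpotent $\pi$-minimax groups are residually finite $\ell$-groups. So the largest torsion-free quotient of $N/N_j$ is an image of $N/R_\ell$, and its Hirsch length is bounded independently of $j$. Therefore some $N_j/N_{j+1}$ is a torsion group. Being minimax, it involves only finitely many primes. For all other primes $p$, every finite $p$-quotient of $N$ is an image of $N/N_j$, which has finite rank.
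\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
By Theorem \ref{thm:known}(i), we are free to replace $\Gamma$ by a finite index subgroup. By Proposition \ref{prop:soluble}, we may assume that its finite quotients are soluble. Proposition \ref{prop:affine} and Lemma \ref{lem:jordan}(ii) then give a finite index normal subgroup $\Gamma_1$ whose image in $H$ is abelian for every primitive quotient $V\rtimes H$.

Let $Q$ be a finite quotient of $\Gamma$. Its Frattini quotient $Q/\Phi(Q)$ is a subdirect product of primitive groups. So the image of $[\Gamma_1,\Gamma_1]$ is a normal subgroup of $Q$ which is abelian modulo $\Phi(Q)$, and hence nilpotent. Lemma \ref{lem:nilpotent} applies to $\Gamma_1$.
\end{proof}

\section{Products of Schur covers}\label{sec:covers}

The group in Theorem \ref{thm:slow} will act on ten copies of a finite grid, by moving the copies separately and by permuting them over certain subsets of the grid. It is modelled on the alternating full groups of \cite{Nekrashevych}. Our first task is to recognise these subsets inside an arbitrary finite quotient.

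\subsection{Compatible parts}

Fix a finite group $Q$ and a homomorphism $\iota:A^*\to Q$.

\begin{defn}
A \emph{splitting} is a finite family of non-trivial homomorphisms $A^*\to Q$ with pairwise commuting images and with pointwise product $\iota$. A \emph{part} is the product of a subfamily of a splitting. A set of parts is \emph{compatible} if its members all come from a single splitting.
\end{defn}

The parts coming from one splitting form a Boolean algebra, with largest element $\iota$ and smallest element the trivial map $\mathbf 0$. Complements and meets satisfy
$$\iota(g)=\phi(g)\phi^c(g),\qquad(\phi\wedge\psi)([g,h])=[\phi(g),\psi(h)].$$
Since $A^*$ is perfect, the Boolean operations do not depend on the splitting.

The next lemma builds direct powers out of relations between pairs; compare the presentations of direct powers in \cite{Bridson}.

\begin{lem}\label{lem:pairs}
A set $\mathcal F$ of pairwise compatible parts is compatible.
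\end{lem}
\begin{proof}
We may assume that $\mathcal F$ is non-empty and closed under complements. Let $\phi,\psi,\chi\in\mathcal F$. We claim that the images of $\phi\wedge\psi$ and $\phi^c\wedge\chi$ commute.

Split $[10]$ into two sets $I,I'$ of size $5$. For all $\eta,\xi\in\mathcal F$, compatibility shows that $\eta(A^*(I))$ commutes with $\xi(A^*(I'))$. As $A^*(I)$ and $A^*(I')$ are perfect, it follows that $(\phi\wedge\psi)(A^*(I))$ commutes with $(\phi^c\wedge\chi)(A^*(I'))$. Conjugation by $\phi(g)\phi^c(h)$ replaces $I$ by $gI$ and $I'$ by $hI'$ in this statement. Since $g,h\in A^*$ are arbitrary, the claim follows.

Let $G$ be generated by the images of the members of $\mathcal F$, and $G_\phi$ by the images of the $\phi\wedge\psi$ with $\psi\in\mathcal F$. By the claim, $G$ is a central product of the perfect groups $G_\phi$ and $G_{\phi^c}$. The group $\bar G=G/Z(G)$ has trivial centre, so $\bar G=\bar G_\phi\times\bar G_{\phi^c}$ for each $\phi$. Direct decompositions of a perfect group have a common refinement, say $\bar G=\prod_y\bar G_y$.

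Let $\alpha_y:A^*\to G$ be the unique lift of the projection of $\iota$ to $\bar G_y$. The images of the $\alpha_y$ commute, by Section \ref{sec:schur}. Modulo the centre, $\phi$ is the projection of $\iota$ to $\bar G_\phi$. By uniqueness of lifts, $\iota$ is the product of all the $\alpha_y$, and $\phi$ is the product of those with $\bar G_y\le\bar G_\phi$.
\end{proof}

\subsection{The presentation}

Let
$$\Lambda=\langle a,b,t\mid ab=ba,\ tat^{-1}=a^2,\ tbt^{-1}=b^2\rangle\cong\Z[1/2]^2\rtimes\Z.$$
For odd $k\ge1$, it acts on $Y_k=(\Z/k\Z)^2$, with $a,b$ the unit translations and $t$ multiplication by $2$.

Colour $\Z/k\Z$ as follows: $\kappa_k(0)=0$, and for $0<x<k$ we put $\kappa_k(x)=1$ if $x$ is odd and $\kappa_k(x)=2$ if $x$ is even. The \emph{type} of a point $(x,z)\in Y_k$ records the colours of $x-1$, $x$, $z-1$ and $z$, and whether $x=z$. Let $\mathcal T$ be the finite set of types which occur for some $k$.

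Each subset of $\mathcal T$ gives a homomorphism $A\to A^{\mathcal T}$, diagonal on the coordinates in the subset and trivial on the others. For a colour $\sigma$, let $U_\sigma$, $U_\sigma^-$, $V_\sigma$, $V_\sigma^-$ be the homomorphisms given by the conditions that $x$, $x-1$, $z$, $z-1$, respectively, has colour $\sigma$. Let $\Delta$ be given by $x=z$, and $P$ by $x=z=0$.

In $W=\Lambda^{10}\rtimes A$, write $\lambda_i$ for the copy of $\lambda\in\Lambda$ in the $i$th factor. The element $\bar\lambda=\lambda_1\cdots\lambda_{10}$ commutes with $A$.

\begin{defn}
Let $\Gamma$ be the quotient of $W*_AA^{\mathcal T}$, where $A$ is embedded diagonally in $A^{\mathcal T}$, by the following relations, for all $i\in[10]$ and all colours $\sigma$:
\begin{enumerate}[(R1)]
\item $a_i$, $b_i$ and $t_i$ centralise $\Alt([10]\setminus\{i\})^{\mathcal T}$;
\item conjugation by $\bar a$ takes $U_\sigma$ to $U_\sigma^-$ and fixes $V_\sigma$, conjugation by $\bar b$ takes $V_\sigma$ to $V_\sigma^-$ and fixes $U_\sigma$, and conjugation by $\bar a\bar b$ fixes $\Delta$;
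\item $t_i$ centralises $P(A)$.
\end{enumerate}
\end{defn}

This group is finitely presented. It acts on $\Omega_k=Y_k\times[10]$: the element $\lambda_i$ acts as $\lambda$ on the \emph{sheet} $Y_k\times\{i\}$, and $(g_\tau)\in A^{\mathcal T}$ sends $(y,i)$ to $(y,g_\tau i)$, where $\tau$ is the type of $y$. The relations are immediate in this action.

Call a subset of $\Omega_k$ \emph{transversal} if it meets each sheet at most once. The conjugates of $P(A)$ supply all $3$-cycles with transversal support, and these generate the alternating group. Thus
\begin{equation}\label{eq:onto}
\text{the image of $\Gamma$ in $\Sym(\Omega_k)$ contains $\Alt(\Omega_k)\cong A_{10k^2}$.}
\end{equation}

\subsection{Finite quotients}

\begin{prop}\label{prop:quotients}
Every finite quotient $Q$ of $\Gamma$ has a normal subgroup $D$ such that $Q/D$ is cyclic and $D$ is an image of $\prod_kA_{10k^2}^*$, where $k$ runs over a finite set of odd positive integers.
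\end{prop}

We fix $Q$ for the rest of this subsection, and regard homomorphisms $A\to\Gamma$ as homomorphisms $A^*\to Q$. Let $\iota$ come from the inclusion $A\le W$. The coordinates of $A^{\mathcal T}$ with non-trivial image form a splitting. So $U_\sigma,U_\sigma^-,V_\sigma,V_\sigma^-,\Delta$ and $P$ are compatible parts, and they satisfy every Boolean identity which holds in all the $Y_k$. In particular,
\begin{gather}
P=U_0\wedge V_0=U_0\wedge\Delta=V_0\wedge\Delta,\qquad U_\sigma\wedge\Delta=V_\sigma\wedge\Delta,\label{eq:diagonal}\\
U_0^c\wedge U_1^-=U_0^c\wedge U_1^c,\qquad V_0^c\wedge V_1^-=V_0^c\wedge V_1^c.\label{eq:parity}
\end{gather}

The group $\Lambda$ acts on parts through conjugation by the $\bar\lambda$, preserving compatibility and the Boolean operations. We write $(x,z)$ for $a^xb^z$, and call images under these elements \emph{translates}. In $Q$, the elements $\bar a$ and $\bar b$ are conjugate to their squares, so they have odd order.

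Let $\mathcal U$, $\mathcal V$, $\mathcal D$ and $\mathcal P$ be the sets of translates of the $U_\sigma$, the $V_\sigma$, $\Delta$ and $P$, respectively. The use of three directions in the next proof goes back to Baumslag \cite{Baumslag}.

\begin{lem}\label{lem:boolean}
The set $\mathcal U\cup\mathcal V$ is compatible. The Boolean algebra $\mathcal B$ it generates contains $\Delta$, and $\bigvee\mathcal P=\iota$.
\end{lem}
\begin{proof}
We use Lemma \ref{lem:pairs} throughout. The parts $U_\sigma$, $V_\sigma$ and $\Delta$ are fixed by $(0,1)$, $(1,0)$ and $(1,1)$ respectively, and any two of these vectors generate $\Z^2$. So a pair of parts from two different families among $\mathcal U,\mathcal V,\mathcal D$ is a translate of a pair of the original parts, and is compatible.

By \eqref{eq:diagonal}, each $q\in\mathcal P$ is a meet of members of any two of these families. Hence it is compatible with every member of the third. Writing $q'\in\mathcal P$ as $u\wedge v$ with $u\in\mathcal U$ and $v\in\mathcal V$, we see that $q$ is also compatible with $q'$. Thus $\mathcal P$ can be adjoined to any compatible subset of $\mathcal U\cup\mathcal V\cup\mathcal D$.

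Let $\epsilon=(\bigvee\mathcal P)^c$, which is fixed by all translations. The part $\eta=\epsilon\wedge U_0$ is fixed by $b$ and lies below $V_0^c$. By \eqref{eq:parity}, $b$ interchanges $\eta\wedge V_1$ and $\eta\wedge V_1^c$. As $b$ acts with odd order, these disjoint parts are equal, so $\eta=\mathbf0$. Now $\epsilon\le U_0^c$, and the same argument with $a$ and $U_1$ gives $\epsilon=\mathbf0$.

Next let $u,u'\in\mathcal U$. Each $q\in\mathcal P$ lies below some $d\in\mathcal D$. The pair $(u',d)$ is a translate of some $(U_\sigma,\Delta)$, so $u'\wedge d=v\wedge d$ for some $v\in\mathcal V$. Hence $u'\wedge q=v\wedge q$, which is compatible with $u$. As $q$ varies, the parts $u'\wedge q$ are compatible with each other and have join $u'$. So $u'$ is compatible with $u$. The same argument applies to $\mathcal V$, and the first assertion follows.

Finally, the parts $(x,x)U_0$ have join $\iota$, and $\Delta\wedge(x,x)U_0=(x,x)P$ lies in $\mathcal B$. Hence $\Delta\in\mathcal B$.
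\end{proof}

Let $Y$ be the set of atoms of $\mathcal B$. It is a splitting, and each coordinate of $A^{\mathcal T}$ gives a product of atoms. By Lemma \ref{lem:boolean}, every atom is a translate of an atom below $P$.

\begin{lem}\label{lem:local}
For $y\in Y$ and $\lambda\in\Lambda$, the element $\lambda_i$ centralises $y(A^*([10]\setminus\{i\}))$. If $y\le P$, then $t_i$ centralises $y(A^*)$.
\end{lem}
\begin{proof}
By (R1), the first assertion holds with $\iota$, $U_\sigma$ or $V_\sigma$ in place of $y$. It passes to translates and complements. It also passes to meets, since $A^*([10]\setminus\{i\})$ is perfect. If $y\le P$, then $y(A^*)$ is generated by the $P(A^*)$-conjugates of $y(A^*([10]\setminus\{i\}))$, so the second assertion follows from (R3).
\end{proof}

\begin{lem}\label{lem:grids}
The set $Y$ is $\Lambda$-invariant. It is a disjoint union of $\Lambda$-sets $Y_k$, for distinct odd $k$, and their origins are the atoms below $P$.
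\end{lem}
\begin{proof}
Let $y_0\le P$ be an atom. Define $\omega:\Z\to\{0,1,2\}$ by $(x,0)y_0\le U_{\omega(x)}$. Since $(z,z)y_0\le\Delta$, it follows from \eqref{eq:diagonal} and (R2) that
$$(x,z)y_0\le U_{\omega(x)}\wedge V_{\omega(z)}\quad\text{for all }x,z\in\Z.$$
An atom is determined by the members of $\mathcal U\cup\mathcal V$ above it. So $\omega$ determines $y_0$, and the stabiliser of $y_0$ in $\Z^2$ is $k\Z^2$, where $k$ is the least period of $\omega$. This period is odd.

By Lemma \ref{lem:local}, $t$ fixes every atom below $P$. Hence it sends $(x,z)y_0$ to $(2x,2z)y_0$, and the translates of $y_0$ form a copy of $Y_k$. Only the origin of $Y_k$ is fixed by $t$, so no other translate lies below $P$. Thus $\omega(x)=0$ exactly when $k$ divides $x$. Now \eqref{eq:parity} forces $\omega=\kappa_k$, so $k$ determines $y_0$.
\end{proof}

Let $Y_k$ be one of these orbits, with origin $y_0$. The stabiliser $K=k\Z[1/2]^2\rtimes\langle t\rangle$ of $y_0$ is generated by the $K$-conjugates of $t$. For $\mu\in K$, the element $(\mu t\mu^{-1})_i=\bar\mu t_i\bar\mu^{-1}$ centralises $y_0(A^*)$. Hence $K^{10}$ centralises $y_0(A^*)$.

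It follows that the conjugate of the homomorphism $y_0$ by $(\lambda^{(1)},\ldots,\lambda^{(10)})\in\Lambda^{10}$ depends only on the points $(\lambda^{(i)}y_0,i)\in\Omega_k$. By Lemma \ref{lem:local}, its restriction to $A^*(I)$ depends only on those points with $i\in I$. These form a transversal set $S$, and we write $X_S$ for the image of the restriction.

Let $D_k$ be the perfect group generated by all the $X_S$. The conjugates of $y_0$ all agree on the centre $A^*(\emptyset)$ of $A^*$, so $Z_k=X_\emptyset$ is central in $D_k$. We obtain homomorphisms
$$\alpha_S:\Alt(S)\to D_k/Z_k$$
for all transversal $S\subseteq\Omega_k$, consistent with inclusions.

\begin{lem}\label{lem:commute}
If $S\subseteq\Omega_k$ and $S'\subseteq\Omega_{k'}$ are disjoint transversal triples in $Y\times[10]$, then $X_S$ and $X_{S'}$ commute. In particular, $D_k$ and $D_{k'}$ commute for $k\ne k'$.
\end{lem}
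\begin{proof}
Let $I,I'$ be the sets of sheets met by $S,S'$. Suppose first that $|I\cap I'|\le1$. Choose atoms $y\in Y_k$ and $y'\in Y_{k'}$, requiring $(y,i)\in S$ and $(y',i)\in S'$ if $I\cap I'=\{i\}$. Either $y\ne y'$ or $I\cap I'=\emptyset$, so $y(A^*(I))$ commutes with $y'(A^*(I'))$. A single element of $\Lambda^{10}$ conjugates these groups to $X_S$ and $X_{S'}$.

In general, choose $u,v\in\Omega_k$ and $u',v'\in\Omega_{k'}$ on four distinct sheets outside $I\cup I'$. The group $X_S$ lies in the group generated by the $X_{\{s,u,v\}}$ with $s\in S$. Likewise $X_{S'}$ lies in the group generated by the $X_{\{s',u',v'\}}$ with $s'\in S'$. The first case applies to each pair of these triples.
\end{proof}

\begin{lem}\label{lem:glue}
The $\alpha_S$ extend to an epimorphism $\Alt(\Omega_k)\to D_k/Z_k$.
\end{lem}
\begin{proof}
We use Carmichael's presentation \cite[Section 6.3]{CM}. For two fixed points $u,v$, an alternating group is generated by the $3$-cycles $g_x=(x\,u\,v)$, with defining relations $g_x^3=(g_xg_{x'})^2=1$ for $x\ne x'$.

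Start with a transversal set $S_0$ of size $10$, and add points one at a time. Suppose that $\theta$ is defined on $\Alt(\Omega')$, where $S_0\subseteq\Omega'$, and extends $\alpha_S$ for all transversal $S\subseteq\Omega'$. Given a new point $w$, choose $u,v\in S_0$ with $\{w,u,v\}$ transversal. Put $g_w=\alpha_{\{w,u,v\}}((w\,u\,v))$, and $g_x=\theta((x\,u\,v))$ for $x\in\Omega'\setminus\{u,v\}$.

The relation $(g_wg_x)^2=1$ holds when $\{w,x,u,v\}$ is transversal. The group $\Alt(\Omega'\setminus\{u,v\})$ is generated by $3$-cycles with transversal support, so its image commutes with $g_w$ by Lemma \ref{lem:commute}. Conjugating by this image gives the relation for every $x$. Hence $\theta$ extends to $\Alt(\Omega'\cup\{w\})$.

Suppose the extension agrees with $\alpha_S$ for $S=\{w,x,x'\}$, and that $S\cup\{x''\}$ is transversal, where $x,x',x''\in\Omega'$ are distinct. Then it agrees with $\alpha_{S\cup\{x''\}}$, because $(w\,x\,x')$ and $(x\,x'\,x'')$ generate the alternating group on these four points. Using points of $S_0$ on unused sheets, we can pass from $\{w,u,v\}$ to any transversal triple in $\Omega'\cup\{w\}$ containing $w$ by such exchanges. This completes the induction.
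\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:quotients}]
By Lemma \ref{lem:glue}, the perfect group $D_k$ is an image of $A^*_{10k^2}$. By Lemma \ref{lem:commute}, the group $D$ generated by the $D_k$ is an image of the product of these covers. It contains the image of $A^{\mathcal T}$ and is normalised by $\Lambda^{10}$, so it is normal in $Q$. Finally, $Q/D$ is an image of the quotient of $W$ by the normal closure of $A$, which is $\Lambda/[\Lambda,\Lambda]\cong\Z$.
\end{proof}

\subsection{Counting subgroups}

For the alternating groups themselves, the following estimate is due to Lubotzky, Pyber and Shalev \cite{LPS}. We give a proof which allows for the centres. It uses Pyber's theorem \cite{Pyber93} that $\Sym(K)$ has $2^{O(K^2)}$ subgroups.

\begin{lem}\label{lem:count}
Let $G=\prod_{m\in F}A_m^*$, where $F$ is a finite set of integers $m\ge10$. Then $\log s_n(G)\le C(\log n/\log\log n)^2$ for large $n$, uniformly in $F$.
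\end{lem}
\begin{proof}
Let $H$ have index at most $n$, and put $L=\log n$.

\emph{The factors involved.} Let $F_H$ be the set of $m$ with $A_m^*\not\le H$. Multiply $H$ by the factors one at a time. The factor $A_m^*$ either leaves the subgroup unchanged or multiplies its order by at least $m$. The product of the factors of the second kind is transitive on $G/H$. The product of the others centralises it, so it acts semiregularly, through a group of order at most $n$. It follows that
$$\prod_{m\in F_H}m\le n^2.$$
The number of sets satisfying this inequality is at most $n^4\prod_{m\ge10}(1+m^{-2})\le2n^4$. So we may fix $F_H$ and assume that $F=F_H$. In particular, $|F|=O(L)$.

\emph{The blocks.} Let $G$ act on the disjoint union of sets $E_m$ of size $m$, and let $\bar H$ be the image of $H$. The $3$-cycles in $\bar H$ generate a group $\prod_B\Alt(B)$, where $B$ runs over its orbits, which we call blocks. Let $b_m$ be the number of blocks in $E_m$.

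We apply Bochert's argument. Choose a set $X$ containing one point of each block. Let $X_1\subseteq X$ be maximal with $\bar H\cap\Sym(X_1)=1$, and put $X_2=X\setminus X_1$. Suppose that $g\in\bar H\cap\Sym(X_2)$ moves a point $x$. Some $h\in\bar H\cap\Sym(X_1\cup\{x\})$ also moves $x$. Then $[g,h]$ is a $3$-cycle supported in $X$, which is impossible. Hence $\prod_m|\Alt(X_j\cap E_m)|\le n$ for $j=1,2$. Since $(i+j)!\le64|A_i|^2|A_j|^2$, we obtain
$$\prod_mb_m!\le n^{C}.$$

Put $\mu_m=m!/\prod_{B\subseteq E_m}|B|!$. The stabiliser $R$ in $G$ of the partition into blocks contains $H$, and has index at least $\prod_m\mu_m/(2\,b_m!)$. So $\prod_m\mu_m\le n^C$. On the other hand, $\mu_m\ge m!/(m-b_m+1)!\ge(m/e)^{b_m-1}$. Together with $\sum_m\log m\le2L$, this gives
\begin{equation}\label{eq:blocks}
\sum_mb_m\log m=O(L).
\end{equation}
There are thus $2^{O(L)}$ choices for the numbers $b_m$, then at most $\prod_mm^{b_m}$ for the block sizes, and then at most $\prod_m\mu_m$ for the partition. Altogether there are $n^{O(1)}$ possible partitions.

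Let $K=\sum_mb_m$. The terms with $m\le L^{1/3}$ contribute at most $L^{2/3}$, since the $m$ are distinct. By \eqref{eq:blocks}, it follows that $K=O(L/\log L)$.

\emph{Subgroups with given blocks.} Each $3$-cycle in $\bar H$ has a unique lift of order $3$ in $G$. This lift lies in $H$, being the fourth power of any lift. The group $M$ generated by these lifts depends only on the partition and is normal in $R$, and $M\le H\le R$.

Now $R/M$ maps to $\Sym(K)$ with kernel of order at most $2^{K+|F|}\le4^K$. There are $2^{O(K^2)}$ choices for the image of $H/M$, and this image has at most $K$ generators. The intersection of $H/M$ with the kernel has at most $2K$ generators. So each image arises from at most $(4^K)^{3K}$ subgroups. In total there are $n^{O(1)}2^{O(K^2)}$ possibilities for $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slow}]
Let $Q$ and $D$ be as in Proposition \ref{prop:quotients}, and let $H\le Q$ have index at most $n$. Given $H\cap D$, there are at most $n$ choices for the cyclic group $HD/D$, and at most $n$ choices for a lift of its generator modulo $H\cap D$. So $s_n(Q)\le n^2s_n(D)$, and Lemma \ref{lem:count} gives the upper bound.

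For the lower bound, let $m=10k^2$ be maximal with $k$ odd and $m!\le n$. Then $m\ge c\log n/\log\log n$. By \eqref{eq:onto}, $\Gamma$ has a quotient of order at most $n$ containing an elementary abelian $3$-group of rank $\lfloor m/3\rfloor$. Hence $\log s_n(\Gamma)\ge cm^2$.
\end{proof}

\section{An example from Fermat numbers}\label{sec:fermat}

Write $F_j=2^{2^j}+1$. These numbers are pairwise coprime. We will encode repeated squaring in a ring, and then pass to a group of elementary matrices, in the spirit of \cite{KN}. To obtain a finite presentation we use the Steinberg cover of that group.

Let $R$ be the $\Z[1/2]$-algebra generated by units $s,t$, idempotents $e,f$ and an element $x$, subject to the following relations, in which $z=sxs^{-1}+1$:
\begin{gather*}
tst^{-1}=s^2,\qquad te=et=e,\qquad f+sfs^{-1}=1-e,\\
xe=ex=2e,\qquad x=sx^2s^{-1}+e,\qquad ze=ez=0.
\end{gather*}
We also adjoin an inverse for $z+e$. The ring $R$ is finitely presented.

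For odd $k$, let $R$ act on a free $\Z/F_{k-1}\Z$-module with basis $v_0,\ldots,v_{k-1}$. We set $sv_i=v_{i+1}$ and $tv_i=v_{2i}$, with indices modulo $k$, and $xv_i=2^{2^i}v_i$ for $0\le i<k$. The idempotent $e$ projects onto $v_0$, and $f$ onto the span of the $v_i$ with $i$ odd. The element $z+e$ acts diagonally with entries $1,F_0,\ldots,F_{k-2}$, which are units. This defines an epimorphism $R\to R_k=M_k(\Z/F_{k-1}\Z)$.

\begin{lem}\label{lem:ring}
Every quotient $\bar R\ne0$ of $R$ of prime power order is a quotient of some $R_k$.
\end{lem}
\begin{proof}
In $\bar R$, the element $s$ has odd order $\nu$. Hence
$$2f=\sum_{j=0}^{\nu-1}(-1)^js^j(1-e)s^{-j}.$$
Modulo the ideal generated by $e$ this reads $2f=1$, which is impossible for an idempotent in a non-zero ring. So $\bar Re\bar R=\bar R$.

Let $k\ge1$ be minimal with $es^ke\ne0$, and put $F=F_{k-1}$. By induction, $xs^je=2^{2^j}s^je$ for $0\le j<k$. Hence $zs^ke=Fs^ke$. Multiplying by $e$ gives $Fes^ke=0$, so the integer $F$ is nilpotent in $\bar R$. The element $w=(1-e)s^ke$ satisfies $(z+e)w=Fw$, and therefore $w=0$.

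Thus $u=s^ke$ satisfies $u=eu$. It follows that $u^\nu=e$ and $u=tu=s^{2k}e=u^2$, so $u=e$. Consequently $Fe=0$, and $es^je$ equals $e$ or $0$ according as $k$ divides $j$ or not. In particular $k$ divides $\nu$, so it is odd, and the elements $s^ies^{-j}$ with $0\le i,j<k$ multiply like matrix units.

The additive span of the $s^je$ is stable under $s,t,e,f$ and $x$, which act on it as they do on the $v_j$. Inverses in a finite ring are powers, so this span is $\bar Re$. The sum of the diagonal matrix units acts as the identity on $\bar Re$, and hence on $\bar Re\bar R=\bar R$. So it equals $1$, and the matrix units span $\bar R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fermat}]
The Steinberg group $\St_n$ of a finitely presented ring is finitely presented for $n\ge4$, by \cite{KM}. Let $\Gamma=\St_5(R)$. Given a finite quotient of $\Gamma$, the elements $r\in R$ for which the generator $x_{12}(r)$ becomes trivial form an ideal $I$ of finite index, and the quotient factors through $\St_5(R/I)$.

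For odd $m$ we have $\St_5(M_k(\Z/m\Z))\cong\SL_{5k}(\Z/m\Z)$. This follows from stability for $K_2$ of semilocal rings \cite{vdK}, Morita invariance, and the vanishing of $K_2(\Z/m\Z)$ \cite[Section 10]{Milnor}. Since $\St_5$ preserves finite products, Lemma \ref{lem:ring} shows that the profinite completion of $\Gamma$ is
$$\prod_{k\text{ odd}}\SL_{5k}(\Z/F_{k-1}\Z).$$
Its finite quotients have unbounded rank, so $\Gamma$ does not have PSG.

Suppose that all but finitely many Fermat numbers are prime. A group generated by elements of prime order $p$ has no proper subgroup of index less than $p$. So for large $n$, an open subgroup of index at most $n$ contains every factor with $F_{k-1}>n$. The remaining factors have $k\le r$, where $r=O(\log\log n)$, and their product has order $n^{O(r^2)}$. It has rank $O(r^3)$, because $\GL_d(\F_p)$ has rank $O(d^2)$ uniformly in $p$ (see \cite{LS}). Hence
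$$s_n(\Gamma)\le n^{C(\log\log n)^5},$$
and the statement of Theorem \ref{thm:gap} fails for every $\gamma>5$.
\end{proof}

A wide interval remains between Theorems \ref{thm:gap} and \ref{thm:slow}, and we have not shown that our examples are residually finite. We close with two questions.

\begin{question}
Is there a finitely presented group without PSG whose subgroup growth is at most $n^{(\log n)^\alpha}$ for some $\alpha<1$?
\end{question}

\begin{question}
Can the group in Theorem \ref{thm:slow} be chosen residually finite?
\end{question}

\end{document}
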